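\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{Example}[Theorem]{Example}
\def\eps{\varepsilon}
\def\aB{\mathbb B}
\def\aC{\mathbb C}
\def\aD{\mathbb D}
\def\cB{\mathcal B}
\def\cF{\mathcal F}
\def\cL{\mathcal L}
\def\cO{\mathcal O}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title[Carath\'eodory hyperbolic coverings]{Carath\'eodory hyperbolic coverings are Stein and hyperconvex}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that a Galois covering of a compact complex manifold is Stein and hyperconvex if bounded holomorphic functions separate its points, even only locally. It is holomorphically convex as soon as the common level sets of these functions have compact components. We also prove that every Carath\'eodory complete manifold is hyperconvex.
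\par The proofs use Poletsky's norming volume forms to normalize the logarithms of bounded holomorphic functions. The upper envelope of the normalized logarithms is a negative plurisubharmonic function whose sublevel sets are totally bounded for the Carath\'eodory distance.
\end{abstract}
\keywords{Carath\'eodory distance, hyperconvex manifolds, Shafarevich conjecture, plurisubharmonic functions}
\subjclass[2020]{Primary: 32Q30; secondary: 32E05, 32F45, 32U10}
\maketitle

\section{Introduction}
In this paper we answer Shafarevich's question for coverings that carry enough bounded holomorphic functions. The question is whether the universal covering of a projective manifold is holomorphically convex \cite{Sh}. One of its sources is the theorem of Siegel \cite{Sie} that a bounded domain in $\aC^n$ covering a compact manifold is a domain of holomorphy. The answer is positive for linear fundamental groups \cite{EKPR} (see \cite{De} for later developments), but the recent preprints \cite{O1,O2} give counterexamples in general. So some hypothesis is needed. The intrinsic form of Siegel's hypothesis is that the covering is {\it Carath\'eodory hyperbolic}, that is, bounded holomorphic functions separate its points.

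Much is known when the covering is a domain. A bounded domain in $\aC^n$ that covers a compact manifold is Carath\'eodory complete by Kim \cite{Ki}, and it is hyperconvex by Yeung \cite[Theorem 2(f)]{Y}. Ivashkovich \cite{I} showed that a domain in a complex manifold that covers a compact K\"ahler manifold is locally Stein. These results depend on the ambient space. An abstract Carath\'eodory hyperbolic covering comes without a boundary, and its deck group may even be solvable \cite{LZ}.

There are two obstacles in the abstract case. First, the Carath\'eodory distance need not define the topology of a manifold (see \cite{JPV1} and the recent paper \cite{Do}), so the usual way of deducing completeness from compactness of the quotient fails. Second, the classical route to hyperconvexity requires more than completeness: it uses the distance from a point as an exhaustion function, and for this all closed balls must be compact. For plane domains the two properties agree \cite{Se,Sib}, while for complex spaces they do not \cite{JPV2}; see \cite{E} for a discussion of domains in $\aC^n$. As far as we know, it has been open whether completeness implies hyperconvexity, already for bounded domains in $\aC^2$.

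We overcome both obstacles. Theorem \ref{T:cov} states that a Galois covering of a compact complex manifold is holomorphically convex and has a bounded plurisubharmonic exhaustion whenever the common level sets of its bounded holomorphic functions have compact components. If the level sets are discrete, the covering is Stein and hyperconvex. We do not assume that the base is K\"ahler, and nothing is assumed about the deck group. Theorem \ref{T:comp} states that every Carath\'eodory complete manifold is hyperconvex. In the latter theorem we claim only hyperconvexity as new; for the classical relations between completeness and holomorphic convexity see \cite{Sib,JP}.

We use a tool from the paper \cite{P} of Poletsky. To compactify a manifold he divided pluricomplex Green functions by their $L^1$ norms with respect to a norming volume form, which substitutes for the missing Harnack inequality. We normalize in a similar way the functions $\log|f|$, where $f$ is holomorphic and $|f|<1$, and take their upper envelope $\rho$. On the sublevel sets of $\rho$, which need not be compact, Montel's theorem holds with uniform convergence. Hence these sets are totally bounded, and this settles the complete case. For coverings it lets us replace, on each sublevel set, all bounded functions by finitely many, and then we count the sheets of the resulting mapping into $\aC^m$.

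Some of the other tools have classical prototypes. Our estimate on the sublevel sets of $\rho$ is a form of the two constants theorem, which yields compactness in a similar way in the theory of Kolmogorov widths \cite{Z}. Counting sheets goes back to the work of Stein \cite{Ste} and Le Barz \cite{LB} on coverings of Stein spaces. The exponential that makes the counting function bounded is taken from Diederich and Forn\ae ss \cite{DF}.

Our method needs holomorphic functions, and we do not know whether one negative strictly plurisubharmonic function on the covering would be enough. In the last section we give examples. They show, in particular, that the hypothesis on level sets cannot be imposed at generic points only.

\section{Carath\'eodory distances}
Throughout the paper $M$ is a connected complex manifold with a countable base, and complex spaces are reduced. We write $\aD$ for the unit disk and $\aB^n$ for the unit ball in $\aC^n$. A {\it bounded exhaustion} of a complex space is a continuous plurisubharmonic function $v<0$ such that the sets $\{v\le-t\}$, $t>0$, are compact. A manifold is {\it hyperconvex} if it is Stein and has a bounded exhaustion.

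Let $\cB$ be the set of holomorphic functions $f$ on $M$ with $|f|\le1$. The Carath\'eodory pseudodistance $c$ is given by
\[\tanh c(x,y)=\sup\{|f(y)|:\ f\in\cB,\ f(x)=0\}.\]
The manifold is {\it Carath\'eodory complete} if $c$ is a distance and every $c$-Cauchy sequence converges in the topology of $M$ (see \cite{JP}). For bounded domains this is the usual completeness of a metric space.

It is more convenient for us to use the pseudodistance
\[d(x,y)=\sup_{f\in\cB}|f(x)-f(y)|.\]
It is continuous by the Cauchy estimates and is preserved by automorphisms of $M$. Since $(f-f(x))/2\in\cB$ for $f\in\cB$, we have $\tanh c\le d\le2\tanh c$. Thus $c$ and $d$ have the same Cauchy sequences and the same totally bounded sets. The words {\it Cauchy} and {\it totally bounded} will refer to $d$, while the words {\it open}, {\it closed}, {\it connected} and {\it compact} will refer to the manifold topology.

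The sets
\[L(x)=\{y\in M:\ d(x,y)=0\}\]
will be called the {\it level sets} of $M$. Recall that the intersection of any family of analytic sets is analytic and coincides, on a given compact set, with the intersection of a finite subfamily. So $L(x)$ is analytic. In particular, it is locally connected, and its components are open in it.

For $s>0$ let $W(x,s)$ be the component of the open set $\{y:\ d(x,y)<s\}$ that contains $x$. We put
\[r(x)=\sup\{s>0:\ W(x,s)\Subset M\},\]
and $r(x)=0$ if there is no such $s$. The function $r$ is invariant under automorphisms, and $W(x,s)\Subset M$ when $0<s<r(x)$.

\begin{Lemma}\label{L:r}
The component $C$ of $L(x)$ containing $x$ is compact if and only if $r(x)>0$. In this case $r$ is bounded below by a positive constant near $x$.
\end{Lemma}
\begin{proof}
The set $C$ is closed and lies in every $W(x,s)$. So it is compact if $r(x)>0$.

Suppose that $C$ is compact. Since $L(x)\setminus C$ is closed, $C$ has an open neighborhood $U\Subset M$ whose boundary does not meet $L(x)$. Then $d(x,\cdot)\ge2s$ on $\partial U$ for some $s>0$. If $y\in U$ and $d(x,y)<s$, the connected set $W(y,s)$ does not meet $\partial U$. Hence it lies in $U$ and $r(y)\ge s$.
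\end{proof}

We will say that $M$ has {\it property} (R) if $\inf_Ar>0$ for every non-empty totally bounded set $A\subset M$. By Lemma \ref{L:r} the level sets of such a manifold have compact components.

\section{Norming volume forms and bounded functions}
For a volume form $V$ on $M$ let $\|u\|_V=\int_M|u|\,dV$. We need the following part of \cite[Theorem 5.1]{P}.

\begin{Theorem}[Poletsky]\label{T:P}
There is a positive continuous volume form $V$ on $M$, and for every compact set $K\subset M$ there is a constant $C(K)>0$, such that every negative plurisubharmonic function $u\not\equiv-\infty$ on $M$ satisfies
\begin{equation}\label{e:norm}
\|u\|_V<\infty\quad\text{and}\quad u\le-C(K)\|u\|_V\ \text{ on }K.
\end{equation}
\end{Theorem}

We fix such a form. Taking $u=-1$ we see that $V(M)<\infty$, so we may assume that $V(M)=1$. For $f\in\cB$, $f\not\equiv0$, the number
\[N(f)=\big\|\log|f|\big\|_V\]
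is finite. Let $\cF$ be the set of those $f$ for which $N(f)\ge1$. By the maximum principle $\log|f|<0$ when $f\in\cF$. We define
\begin{equation}\label{e:rho}
\rho(x)=\sup_{f\in\cF}\frac{\log|f(x)|}{\sqrt{N(f)}}.
\end{equation}
We divide by the square root of the norm, and not by the norm itself, to make the envelope continuous.

\begin{Lemma}\label{L:rho}
The function $\rho$ is continuous and plurisubharmonic on $M$, and $-1\le\rho<0$.
\end{Lemma}
\begin{proof}
The constant $e^{-1}$ belongs to $\cF$ and $N(e^{-1})=1$. Hence $\rho\ge-1$. Let $K$ be a compact set and $C=C(K)$. By (\ref{e:norm}), for $f\in\cF$ we have
\[\frac{\log|f|}{\sqrt{N(f)}}\le-C\sqrt{N(f)}\le-C\quad\text{on }K.\]
Thus $\rho\le-C$ on $K$, and the functions with $N(f)>C^{-2}$ do not contribute to (\ref{e:rho}) on $K$. Therefore on $K$ the function $\rho$ is the supremum of the functions
\[u_f=\max\{-1,\ N(f)^{-1/2}\log|f|\},\qquad 1\le N(f)\le C^{-2}.\]
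If $1\le N\le C^{-2}$, the function $s\mapsto\max\{-1,N^{-1/2}\log s\}$ is Lipschitz on $[0,1]$ with the constant $N^{-1/2}e^{\sqrt N}\le e^{1/C}$. It follows that
\[|\rho(x)-\rho(y)|\le e^{1/C}d(x,y),\qquad x,y\in K.\]
So $\rho$ is continuous, and a continuous supremum of plurisubharmonic functions is plurisubharmonic.
\end{proof}

For $t>0$ let $A_t=\{\rho\le-t\}$. These sets are closed but need not be compact. The next theorem shows that bounded holomorphic functions behave on them as they do on compact sets.

\begin{Theorem}\label{T:montel}
Let $t>0$.
\begin{enumerate}
\item If a sequence in $\cB$ converges locally uniformly on $M$, then it converges uniformly on $A_t$.
\item For every $\eps>0$ there is a mapping $F=(f_1,\dots,f_m)$ with $f_i\in\cB$ such that
\[d(x,y)\le|F(x)-F(y)|+\eps,\qquad x,y\in A_t.\]
\item The set $A_t$ is totally bounded.
\end{enumerate}
\end{Theorem}
\begin{proof}
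Let $h_j\in\cB$ converge locally uniformly to $h$, and let $g_j=(h_j-h)/2\in\cB$. We may disregard the indices for which $g_j\equiv0$. If $K$ is a closed coordinate ball, then
\[N(g_j)\ge-V(K)\log\max_K|g_j|\to\infty.\]
So $g_j\in\cF$ for large $j$, and (\ref{e:rho}) gives
\[|g_j|\le\exp\Big(-t\sqrt{N(g_j)}\Big)\quad\text{on }A_t.\]
This proves (1).

By (1) and Montel's theorem the restrictions of functions from $\cB$ to $A_t$ form a compact set in the supremum norm. Choose $f_1,\dots,f_m\in\cB$ so that every $f\in\cB$ differs on $A_t$ from one of them by at most $\eps/2$. Then $|f(x)-f(y)|\le|F(x)-F(y)|+\eps$ for $x,y\in A_t$, and (2) follows.

The set $F(A_t)$ is bounded, so it splits into finitely many sets of diameter at most $\eps$. By (2) their preimages in $A_t$ have $d$-diameter at most $2\eps$. This proves (3).
\end{proof}

\begin{Corollary}\label{C:comp}
If $M$ is Carath\'eodory complete, then $\rho$ is a bounded exhaustion of $M$.
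\end{Corollary}
\begin{proof}
Every sequence in the totally bounded set $A_t$ has a Cauchy subsequence. This subsequence converges in $M$, and its limit lies in the closed set $A_t$. Hence $A_t$ is compact.
\end{proof}

\section{The existence of bounded exhaustions}
Without completeness a divergent sequence may stay in one of the sets $A_t$. We now show that property (R) allows us to correct $\rho$ along such sequences. We begin with a single set $A_t$. The Levi form of a function $\phi$ is denoted by $\cL\phi$.

\begin{Lemma}\label{L:cells}
Suppose that $M$ has property {\rm(R)} and $t>0$. Then there is a continuous function $u<0$ on $A_t$ that is plurisubharmonic on $\{\rho<-t\}$ and such that the sets $\{x\in A_t:\ u(x)\le-\eps\}$, $\eps>0$, are compact.
\end{Lemma}
\begin{proof}
We may assume that $A=A_t$ is not empty. By Theorem \ref{T:montel} and property (R) there are a number $s$ with $0<s<\inf_Ar$ and a mapping $F=(f_1,\dots,f_m)$, $f_i\in\cB$, such that
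\begin{equation}\label{e:F}
d(x,y)\le|F(x)-F(y)|+s/4,\qquad x,y\in A.
\end{equation}
We cover the compact set $\overline{F(A)}$ by finitely many open balls $B_\alpha\subset\aC^m$ of radius $s/4$ with centers $F(x_\alpha)$, $x_\alpha\in A$. Let $\chi_\alpha\ge0$ be smooth functions with compact supports in $B_\alpha$ such that $\sum\chi_\alpha=1$ on $F(A)$. Put
\[E_\alpha=A\cap F^{-1}(\supp\chi_\alpha),\qquad D_\alpha=\{y\in M:\ d(x_\alpha,y)<s/2\}.\]
The set $E_\alpha$ is closed, $D_\alpha$ is open, and $E_\alpha\subset D_\alpha$ by (\ref{e:F}).

A {\it cell} with the label $\alpha$ is a non-empty set $E=E_\alpha\cap W$, where $W$ is a component of $D_\alpha$. We write $\alpha(E)$ for the label and regard cells with different labels as different. A cell is closed, because it is obtained from $E_\alpha$ by removing the other components of $D_\alpha$. If $x\in E$, then $d(x,\cdot)<s$ on the connected set $W$. So $W\subset W(x,s)\Subset M$, and $E$ is compact.

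The cells form a locally finite family in $M$. Indeed, there are finitely many labels, and the complement of $E_\alpha$ and the components of $D_\alpha$ form an open cover of $M$ whose members meet at most one cell with the label $\alpha$. Consequently there are at most countably many cells, and each of them meets only finitely many others.

Consider the graph whose vertices are the cells and whose edges join intersecting cells. We number its connected components by positive integers and choose a base vertex in each of them. For a cell $E$ in the $i$-th component let $\ell(E)$ be $i$ plus the graph distance from $E$ to the base vertex. For every $k$ only finitely many cells satisfy $\ell(E)\le k$, and $|\ell(E)-\ell(E')|\le1$ when $E$ meets $E'$. We define
\[\lambda(x)=\sum_{E\ni x}\ell(E)\,\chi_{\alpha(E)}(F(x)),\qquad x\in A.\]
If $\chi_\alpha(F(x))\ne0$, then $x$ lies in exactly one cell with the label $\alpha$. So $\lambda(x)$ is a convex combination of the numbers $\ell(E)$ with $E\ni x$. It follows that every set $\{\lambda\le k\}$ is contained in a finite union of cells.

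Let us describe $\lambda$ near a point $x_0\in A$. Let $E_{\alpha_i}\cap W_i$, $1\le i\le p$, be the cells containing $x_0$, and let $\ell_i$ be the values of $\ell$ on them. The labels $\alpha_i$ are distinct. Take a neighborhood $U$ of $x_0$ that lies in all $W_i$ and meets no other cell. If a point $x\in U\cap A$ is not in the $i$-th cell, then $x\notin E_{\alpha_i}$ and $\chi_{\alpha_i}(F(x))=0$. Therefore
\[\lambda=\sum_{i=1}^p\ell_i\,\chi_{\alpha_i}\circ F\quad\text{and}\quad\sum_{i=1}^p\chi_{\alpha_i}\circ F=1\quad\text{on }U\cap A.\]
If $l=\min\ell_i$, then each $\ell_i$ equals $l$ or $l+1$. Hence
\begin{equation}\label{e:loc}
\lambda=l+\phi\circ F\quad\text{on }U\cap A,
\end{equation}
where $\phi$ is the sum of a subfamily of the functions $\chi_\alpha$. In particular, $\lambda$ is continuous. Only finitely many functions $\phi$ can occur, so there is a constant $b>0$, independent of $x_0$, such that
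\[|\partial\phi(\xi)|\le b|\xi|\quad\text{and}\quad|\cL\phi(\xi)|\le b|\xi|^2\]
at all points of $\aC^m$ and for all $\xi\in\aC^m$.

Now let $a=1/(8m)$, $\eta=a/(2b)$ and
\[u=-\exp\big(-\eta\lambda-a|F|^2\big).\]
This function is negative and continuous on $A$. Since $|u|\le e^{-\eta\lambda}$, the closed set $\{u\le-\eps\}$ lies in a finite union of cells and is compact.

It remains to check plurisubharmonicity. If $\rho(x_0)<-t$, then by (\ref{e:loc}) in a full neighborhood of $x_0$ we have $u=-e^{-\eta l}e^{-\theta\circ F}$, where $\theta(w)=\eta\phi(w)+a|w|^2$. At the points $w$ with $|w|^2\le m$, and thus at all points of $F(M)$,
\[\cL\theta(\xi)\ge\frac a2|\xi|^2\quad\text{and}\quad
|\partial\theta(\xi)|^2\le\Big(\frac a2+a\sqrt m\Big)^2|\xi|^2\le\frac{9a}{32}|\xi|^2.\]
Hence $\cL(-e^{-\theta})=e^{-\theta}\big(\cL\theta-|\partial\theta|^2\big)\ge0$ at these points. Since $F$ is holomorphic, $u$ is plurisubharmonic near $x_0$.
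\end{proof}

\begin{Theorem}\label{T:exh}
Every manifold with property {\rm(R)} has a bounded exhaustion.
\end{Theorem}
\begin{proof}
Let $K_k$, $k\ge1$, be an increasing sequence of compact sets whose interiors cover $M$. Let $u_k$ be the function from Lemma \ref{L:cells} for $t=1/k$. After multiplication by a positive constant we may assume that $u_k\le-1$ on the compact set $K_k\cap A_{1/k}$. Put
\[v_k=\begin{cases}\max\{\rho,\ u_k-2/k\}&\text{on }\{\rho<-1/k\},\\ \rho&\text{on }\{\rho>-2/k\}.\end{cases}\]
On the intersection of these two open sets $u_k-2/k<\rho$, so the two definitions agree. Thus $v_k$ is continuous and plurisubharmonic on $M$, and $\rho\le v_k<0$. Since $\rho\ge-1$, we also have $v_k=\rho$ on $K_k$.

It follows that $v=\sup_kv_k$ is locally the maximum of finitely many functions $v_k$. So it is negative, continuous and plurisubharmonic. If $v(x)\le-3/k$, then $\rho(x)\le-3/k$ and $u_k(x)\le-1/k$. Hence the closed set $\{v\le-3/k\}$ lies in the compact set $\{x\in A_{1/k}:\ u_k(x)\le-1/k\}$.
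\end{proof}

\section{Holomorphic convexity}
To pass from exhaustions to holomorphic functions we use three classical results.
\begin{enumerate}
\item[(a)] (Cartan \cite{C}.) Let $Z$ be an open subset of $M$ and $F:Z\to\aC^m$ a holomorphic mapping all of whose fibers have compact components. Let $\pi$ be the projection of $Z$ onto the set of these components. Then this set, with the quotient topology and the sheaf $\pi_*\cO_Z$, is a complex space, and $\pi$ is proper and holomorphic.
\item[(b)] (Forn\ae ss and Narasimhan \cite[Theorem 5.3.1]{FN}.) A continuous real function on a complex space is plurisubharmonic if and only if its composition with every holomorphic mapping of $\aD$ into the space is subharmonic. In particular, uniform limits of continuous plurisubharmonic functions are plurisubharmonic.
\item[(c)] (Narasimhan \cite{N}.) A complex space with a continuous strictly plurisubharmonic function that tends to $+\infty$ at infinity is Stein.
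\end{enumerate}

The following lemma is of a standard kind, and we include the proof for completeness.

\begin{Lemma}\label{L:stein}
Let $S$ be a complex space with a bounded exhaustion $w$. If every point of $S$ is an isolated zero of a bounded holomorphic mapping of $S$ into some $\aC^m$, then $S$ is Stein.
\end{Lemma}
\begin{proof}
Let $p\in S$ be an isolated zero of a bounded holomorphic mapping $G$. Choose a neighborhood of $p$ that contains no other zeros of $G$ and has a closed embedding $z$ into a ball of radius $2$ centered at $z(p)=0$. Take $\eps>0$ such that $|G|^2>2\eps$ on $\{|z|=1\}$. Let $\psi=\max\{|G|^2,\eps(1+|z|^2)\}$ on $\{|z|<1\}$ and $\psi=|G|^2$ on the rest of $S$. The function $\psi$ is bounded, continuous and plurisubharmonic, and it is strictly plurisubharmonic near $p$. If $k$ is large, then
\[w_p=\max\{\psi-\sup\psi-1,\ kw\}\]
is a bounded exhaustion of $S$ that is strictly plurisubharmonic in a neighborhood of $p$.

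Countably many of these neighborhoods, corresponding to points $p_j$, cover $S$. The series $w^*=\sum_j2^{-j}w_{p_j}/\sup|w_{p_j}|$ converges uniformly, and its sum is a strictly plurisubharmonic bounded exhaustion. Now we apply (c) to $w^*-\log(-w^*)$.
\end{proof}

\begin{Proposition}\label{P:conv}
Suppose that $M$ has a bounded exhaustion $v$ and that the level sets of $M$ have compact components. Then $M$ is holomorphically convex. If the level sets are discrete, then $M$ is Stein.
\end{Proposition}
\begin{proof}
Let $S$ be the set of all components of level sets, with the quotient topology, and let $\pi:M\to S$ be the projection. The fibers of $\pi$ are compact connected analytic sets, so $v$ is constant on them. Thus $v=w\circ\pi$, where $w$ is continuous on $S$ and has compact sets $\{w\le-t\}$, $t>0$.

The open set $M_t=\{v<-t\}$ is relatively compact and is a union of fibers of $\pi$. The sets $\{(x,y):\ f(x)=f(y)\}$, $f\in\cB$, are analytic in $M\times M$. Hence there is a mapping $F=(f_1,\dots,f_m)$, $f_i\in\cB$, such that for $x,y\in M_t$ the equality $F(x)=F(y)$ holds if and only if $d(x,y)=0$. The components of the fibers of $F|_{M_t}$ are then exactly the fibers of $\pi$ in $M_t$. By (a) the open set $\pi(M_t)$ with the sheaf $\pi_*\cO_M$ is a complex space, and $\pi$ is proper over it. Letting $t\to0$ we see that $S$ is a complex space and $\pi$ is proper and holomorphic.

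The mapping $F$ descends to a bounded holomorphic mapping on $S$. Since the components of a level set are open in it, the fibers of this mapping are discrete in $\pi(M_t)$. So every point of $S$ is an isolated zero of a bounded holomorphic mapping.

Let us show that $w$ is plurisubharmonic. Take a holomorphic mapping $g:\aD\to S$ and a point $\zeta_0\in\aD$. The analytic set $\{(\zeta,x)\in\aD\times M:\ g(\zeta)=\pi(x)\}$ projects properly onto $\aD$. Each of its countably many irreducible components projects onto a point or onto $\aD$, so one of them projects onto $\aD$. In this component there is a germ of a holomorphic curve that passes through a point over $\zeta_0$ and does not lie over $\zeta_0$. We can parametrize it as $\tau\mapsto(\zeta_0+\tau^k,x(\tau))$. Then $w(g(\zeta_0+\tau^k))=v(x(\tau))$ is subharmonic in $\tau$, and so $w\circ g$ is subharmonic near $\zeta_0$. By (b) the function $w$ is a bounded exhaustion of $S$.

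By Lemma \ref{L:stein} the space $S$ is Stein. Since $\pi$ is proper, $M$ is holomorphically convex. If the level sets are discrete, then $S=M$.
\end{proof}

\section{Complete manifolds and coverings}
The level sets of a Carath\'eodory complete manifold are points. So Corollary \ref{C:comp} and Proposition \ref{P:conv} give our first result.

\begin{Theorem}\label{T:comp}
Every Carath\'eodory complete complex manifold is hyperconvex.
\end{Theorem}

Combining Lemma \ref{L:r}, Theorem \ref{T:exh} and Proposition \ref{P:conv} we get a criterion that does not require $c$ to be complete, or even to be a distance.

\begin{Theorem}\label{T:R}
A manifold with property {\rm(R)} is holomorphically convex and has a bounded exhaustion. If its level sets are discrete, then it is Stein and hyperconvex.
\end{Theorem}

Now we can prove the main theorem. Its first hypothesis holds for every Galois covering of a compact complex manifold.

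\begin{Theorem}\label{T:cov}
Suppose that the images of a compact set $K\subset M$ under automorphisms of $M$ cover $M$.
\begin{enumerate}
\item If the level sets of $M$ have compact components, then $M$ is holomorphically convex and has a bounded exhaustion.
\item If the level sets of $M$ are discrete, then $M$ is Stein and hyperconvex.
\end{enumerate}
\end{Theorem}
\begin{proof}
By Lemma \ref{L:r} the function $r$ has a positive lower bound on $K$. Since $r$ is invariant under automorphisms, this bound holds on all of $M$. So $M$ has property (R), and Theorem \ref{T:R} applies.
\end{proof}

The level sets are discrete when $M$ is Carath\'eodory hyperbolic. They are also discrete when the Carath\'eodory--Reiffen metric $\sup_{f\in\cB}|df(\xi)|$ is positive on non-zero tangent vectors $\xi$, because then finitely many functions from $\cB$ embed a neighborhood of any given point. Moreover, discreteness passes from a manifold to its coverings, since a covering mapping sends level sets into level sets. This proves the next statement.

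\begin{Corollary}\label{C:univ}
Let $X$ be a compact complex manifold. Suppose that some covering of $X$, not necessarily Galois, is Carath\'eodory hyperbolic or has a non-degenerate Carath\'eodory--Reiffen metric. Then the universal covering of $X$ is Stein and hyperconvex.
\end{Corollary}

Shafarevich's question is often asked for normal varieties. Level sets of a complex space are defined by its bounded holomorphic functions in the same way as before.

\begin{Corollary}\label{C:normal}
Let $Y$ be a connected Galois covering of a compact normal complex space $X$. If the level sets of $Y$ have compact components, then $Y$ is holomorphically convex. If they are discrete, then $Y$ is Stein.
\end{Corollary}
\begin{proof}
Let $X'\to X$ be a resolution of singularities and $M=Y\times_XX'$. Then $M$ is a connected manifold and a Galois covering of $X'$, and $\sigma:M\to Y$ is a proper modification. By normality $\cO(M)=\sigma^*\cO(Y)$. So the level sets of $M$ are the preimages of the level sets of $Y$, and their components are compact. By Theorem \ref{T:cov} the manifold $M$ is holomorphically convex, and hence so is $Y$. If the level sets of $Y$ are discrete, then $Y$ has no compact analytic subsets of positive dimension and is therefore Stein.
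\end{proof}

Stehl\'e \cite{St} proved that a locally trivial holomorphic fiber bundle with a Stein base and a hyperconvex fiber is Stein. So the Serre problem has a positive answer for the fibers considered above.

\begin{Corollary}
A locally trivial holomorphic fiber bundle over a Stein manifold is Stein if its fiber is Carath\'eodory complete, or is a Carath\'eodory hyperbolic Galois covering of a compact complex manifold.
\end{Corollary}

\section{Examples}
We begin with a class of manifolds to which Theorem \ref{T:R} applies in the absence of automorphisms.

\begin{Example}
Let $\dim M=n$ and $\delta>0$. Suppose that for every $x\in M$ there are holomorphic mappings $h:\aB^n\to M$ and $F:M\to\aB^n$ such that $h(0)=x$, $F(x)=0$ and $|\det(F\circ h)'(0)|\ge\delta$. In other words, the Carath\'eodory and Kobayashi--Eisenman volume forms of $M$ are uniformly comparable. Then $M$ is Stein and hyperconvex.

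Indeed, let $G=F\circ h$. By the Schwarz lemma $\|G'(0)\|\le1$, so all singular values of $G'(0)$ are at least $\delta$. By the Cauchy estimates there is $\eps\in(0,1)$, depending only on $n$ and $\delta$, such that $\|G'(z)-G'(0)\|\le\delta/2$ for $|z|\le\eps$. Hence $|G(z)-G(z')|\ge\delta|z-z'|/2$ on this closed ball, and $h$ is injective there. So $U=h(\{|z|<\eps\})$ is a relatively compact open neighborhood of $x$. Since $d(x,y)\ge|F(y)|$, we have $L(x)\cap U=\{x\}$ and $d(x,\cdot)\ge\delta\eps/2$ on $\partial U$. Thus the level sets are discrete and $r\ge\delta\eps/2$ on $M$.

If $F$ can be taken to be an embedding whose image contains a ball of a fixed radius $a$ centered at $0$, then $h(z)=F^{-1}(az)$ will do. So this example contains the hyperconvexity of uniformly squeezing domains \cite[Theorem 2(f)]{Y}.
\end{Example}

\begin{Example}
Let $n\ge2$. The level sets of $\aB^n\setminus\{0\}$ are points, so $r>0$ everywhere, but this manifold is not holomorphically convex. Hence the uniformity in property (R) cannot be dropped. The manifold $\aC^n\setminus\{0\}$ covers a Hopf manifold, consists of one level set and is not holomorphically convex either. The converse of Theorem \ref{T:comp} is false, since a hyperconvex manifold may have no non-constant bounded holomorphic functions \cite{A}.
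\end{Example}

\begin{Example}
In Theorem \ref{T:cov} it is not enough that the level sets be discrete outside a proper analytic subset, even when the base is projective.

Let $Y$ be a projective manifold of dimension $k$ with a connected Galois covering $Y'$ that is not holomorphically convex. For instance, let $Y=\aC^2/\Lambda$ be a simple abelian surface and $Y'=\aC^2/\Lambda'$, where $\Lambda'\subset\Lambda$ has rank $3$. Then $Y'$ is a Cousin group: it is not compact, and its holomorphic functions are constant. Let $Z$ be a compact smooth quotient of $\aB^n$ with $n>2k$, and let $z_0\ne z_1$ be points of $Z$.

Let $X\subset Y\times Z$ be the intersection of $k$ general hypersurfaces of large degree containing $Y\times\{z_0\}$. Since $n>2k$, it is smooth of dimension $n$ by \cite{AK}. By the Lefschetz theorem $X$ is connected and $\pi_1(X)=\pi_1(Y\times Z)$. So the preimage $M$ of $X$ in $Y'\times\aB^n$ is a connected Galois covering of $X$.

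The hypersurfaces cut $Y\times\{z_1\}$ in a non-empty finite set, so the projection $X\to Z$ is generically finite. The level sets of $M$ lie in the fibers of the projection $M\to\aB^n$. Hence they are discrete outside a proper analytic subset of $M$. But $M$ contains a copy of $Y'$ as a closed submanifold, and therefore it is not holomorphically convex. If $Y'$ is the universal covering of the surface constructed in \cite{O1}, then $M$ is the universal covering of $X$.
\end{Example}

\end{document}
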